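\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\lb}{\langle}
\newcommand{\rb}{\rangle}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\Mvar}{\mathcal M_{\rm var}^{\rm loc}}

\begin{document}

\title[The Davis inequality in noncommutative $L^1$]
{The Davis inequality and stochastic integration in noncommutative $L^1$-spaces}
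\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the two-sided estimates for stochastic integrals with respect to cylindrical continuous local martingales from UMD spaces to the trace class and to all other tracial noncommutative $L^1$-spaces. The main step is a Davis theorem for noncommutative martingales: the norm of the Hardy space $H^1$ of Pisier and Xu is equivalent to the integral of the distribution function of the maximal function, and also to the unconditional norm in $L^1$. We further show that noncommutative $L^p$-spaces have the decoupling property for $0<p\leq 1$. The proofs are based on adapted weights whose size is measured by the Fuglede--Kadison determinant.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Estimates for stochastic integrals of operator-valued processes are the basic tool in the theory of stochastic evolution equations. In \cite{VY} Veraar and Yaroslavtsev introduced the class $\Mvar(H)$ of cylindrical continuous local martingales $M$ on a Hilbert space $H$ which admit a quadratic variation $[[M]]$, with operator density $Q_M$. For a UMD Banach space $X$ they characterized the integrable $\mathcal L(H,X)$-valued processes $\Phi$ and proved that
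\begin{equation}\label{eq:VY}
\E\sup_{t\geq0}\Big\|\int_0^t\Phi\ud M\Big\|^s\eqsim_{s,X}
\E\|\Phi Q_M^{1/2}\|^s_{\gamma(L^2(\R_+,[[M]];H),X)},\qquad 0<s<\infty .
\end{equation}
For Brownian motion this is due to van Neerven, Veraar and Weis \cite{NVW}. It was later extended to martingales with jumps by Yaroslavtsev \cite{Y}, and tail estimates were obtained in \cite{BY}.

The UMD property is necessary for \eqref{eq:VY} (see \cite{Ga86}). Nevertheless there is a complete theory for $X=L^1(\mu)$. By Fubini's theorem and the inequality of Davis \cite{Davis}, the estimate \eqref{eq:VY} holds there for $s=1$ once the supremum is moved inside the norm. In particular the upper estimate survives. Spaces with such one-sided estimates have been studied in \cite{Ga90,CV,CG,CCV} under the names UMD$^-$ and \emph{decoupling property}, with $L^1(\mu)$ as the principal example.

The trace class $S^1$ is the state space of quantum mechanics, and is the natural next case. Here Fubini's theorem is not available, and to our knowledge even the upper estimate was unknown. By the noncommutative Khintchine inequality \cite{LPP}, the $\gamma$-norm of an $S^1$-valued process is an infimum over its decompositions into a row part and a column part. The best decomposition depends on the future of the process, so the two parts cannot be integrated separately. In $S^p$ with $1<p<2$ this is repaired by Stein's inequality, which fails for $p=1$.

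The same difficulty is present in the theory of noncommutative martingales. Pisier and Xu \cite{PX} defined the Hardy space $H^1$ by means of \emph{adapted} row and column decompositions. They showed that martingales in $H^1$ converge unconditionally in $L^1$. As far as we know, the converse has remained open since then. A characterization of $H^1$ by a single maximal function has been missing as well. The maximal norm $L^1(\ell^\infty)$ of \cite{Junge} does not provide one, by a result of Junge and Xu \cite{JX}. A substitute in terms of row and column maximal functions was given by Hong, Junge and Parcet \cite{HJP}.

\medskip

The aim of this paper is to settle these questions. Let $(\N,\tau)$ be a semifinite von Neumann algebra. For $x=(x_k)_{k\leq n}$ in $L^1(\N)$ put
\begin{equation}\label{eq:max}
\|x\|_{\max}=\int_0^\infty\inf\Big\{\tau(1-e):\ e\in\N\text{ a projection},\
\max_k\|ex_ke\|_\infty\leq\lambda\Big\}\ud\lambda .
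\end{equation}
If $\N$ is commutative, this is $\|\max_k|x_k|\|_1$. The integrand is the quantity estimated in Cuculescu's weak type inequality \cite{Cuc}; related quasi-norms appear in \cite{HJP,CR}. Our main result, Theorem \ref{thm:davis}, states that every noncommutative martingale $x$ with differences $(d_k)$ satisfies
\[
\|x\|_{H^1}\eqsim\|x\|_{\max}\eqsim\E\Big\|\sum_k r_kd_k\Big\|_1
\eqsim\max_{\eps_k=\pm1}\Big\|\sum_k\eps_kd_k\Big\|_1
\]
with absolute constants, where $(r_k)$ is a Rademacher sequence. In Theorem \ref{thm:dec} we prove that $L^p(\N)$ has the decoupling property for $0<p\leq1$.

For stochastic integrals with values in $X=L^1(\N)$ this gives the two-sided estimate
\[
\Big\|\int_0^\cdot\Phi\ud M\Big\|_{\max}\eqsim
\E\|\Phi Q_M^{1/2}\|_{\gamma(L^2(\R_+,[[M]];H),X)} .
\]
Moreover, $v\Phi$ is integrable for all bounded scalar functions $v$ if and only if the $\gamma$-norm is finite almost surely. The estimate \eqref{eq:VY} holds for all $s$ after a supremum over $|v|\leq 1$ is taken on the left (Theorem \ref{thm:int}). Integrators with jumps, about which a question is raised in the introduction of \cite{VY}, are treated in Corollary \ref{cor:jumps}.

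\medskip

The proofs use increasing adapted weights $A_k\geq1$ which are built by greedy rules. If the size of a weight is measured by $\tau(\log A)$, then these rules are within a constant factor of the best weight chosen with knowledge of the future (Propositions \ref{prop:weights} and \ref{prop:max}).

We close with the sources of some ideas. Potential arguments of this kind are standard for online covering problems \cite{BN}. Gaussian integration by parts for resolvents is used as in \cite{HT}. Complex analysis already plays a role in the Khintchine inequalities for $p\leq 1$ of \cite{LPP,PR}. Lemma \ref{lem:cuc} is a logarithmic variant of the construction in \cite{Cuc}. Splitting a martingale along projections at all dyadic levels goes back to Randrianantoanina \cite{Ran}. Noncommutative Davis decompositions based on square functions are due to Junge and Mei \cite{JM} and Perrin \cite{Per}.

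\medskip

Outline:
\begin{itemize}
\item Section \ref{sec:prel} collects facts on maximal functions and determinants.
\item Section \ref{sec:weights} introduces the weights and proves the decoupling inequality.
\item Section \ref{sec:davis} contains the Davis theorem.
\item Section \ref{sec:int} applies both results to stochastic integration.
\end{itemize}

\section{Preliminaries}\label{sec:prel}

We write $a\lesssim b$ if $a\leq Cb$ for an absolute constant $C$, and indicate any dependence of $C$ by subscripts. Throughout, $(r_k)$ is a Rademacher sequence and $(\gamma_k)$ is a sequence of independent complex Gaussian variables with $\E|\gamma_k|^2=1$. Both are independent of all other data.

\subsection{Noncommutative martingales}
Let $\N$ be a von Neumann algebra with a normal faithful semifinite trace $\tau$. We refer to \cite{FaK} for the spaces $L^p(\N)$, where $\|x\|_p^p=\tau(|x|^p)$. For $p\leq1$ the functional $\|\cdot\|_p^p$ is subadditive. Finitely many elements of $L^p(\N)$ can be approximated by elements of one corner $e\N e$ with $\tau(e)<\infty$. Projections satisfy
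$\tau(1-e\wedge f)\leq\tau(1-e)+\tau(1-f)$.

Let $\N_0\subseteq\dots\subseteq\N_n$ be unital von Neumann subalgebras on which $\tau$ is semifinite, with trace preserving conditional expectations $\cE_k$. A \emph{martingale} is a sequence $x=(x_k)_{k=0}^n$ in $L^1(\N)$ with $x_k=\cE_kx_n$. We always assume $x_0=0$ and write $d_k=x_k-x_{k-1}$. As in \cite{PX},
\[
\|x\|_{H^1}=\inf\Big\{\Big\|\Big(\sum_k y_ky_k^*\Big)^{1/2}\Big\|_1+\Big\|\Big(\sum_k z_k^*z_k\Big)^{1/2}\Big\|_1\Big\},
\]
where $d_k=y_k+z_k$ runs over all decompositions into \emph{martingale differences}.

We will use Cuculescu's inequality \cite{Cuc}: if $0\leq a\in L^1(\N)$ and $\lambda>0$, there is a projection $f$ with $f\cE_k(a)f\leq\lambda$ for all $k$ and $\tau(1-f)\leq\tau(a)/\lambda$.

\subsection{The maximal function}
Let $m_x(\lambda)$ denote the integrand in \eqref{eq:max}. It is nonincreasing, so
\begin{equation}\label{eq:dyadic}
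\|x\|_{\max}\leq\sum_{j\in\Z}2^jm_x(2^j)\leq2\|x\|_{\max}.
\end{equation}

\begin{lemma}\label{lem:max}
For finite sequences $x,y$ in $L^1(\N)$ the following hold.
\begin{enumerate}
\item $\|x+y\|_{\max}\leq2\|x\|_{\max}+2\|y\|_{\max}$ and $\|x^*\|_{\max}=\|x\|_{\max}$.
\item $\frac12\max_k\|x_k\|_1\leq\|x\|_{\max}\leq\sum_k\|x_k\|_1$.
\item If $-a\leq x_k\leq a$ for all $k$, then $\|x\|_{\max}\leq\|a\|_1$.
\item If $f$ is a projection and $x_k=fx_kf$ for all $k$, then $m_x$ is the same in $\N$ and in $f\N f$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1) note that $m_{x+y}(2\lambda)\leq m_x(\lambda)+m_y(\lambda)$. The upper bound in (2) follows by taking $e=\bigwedge_k\one_{[0,\lambda]}(|x_k|)$. For the lower bound write $x_k=ex_ke+(1-e)x_k+ex_k(1-e)$. By the subadditivity of distribution functions \cite{FaK}, $\|ex_ke\|_\infty\leq\lambda$ implies $\tau(\one_{(\lambda,\infty)}(|x_k|))\leq2\tau(1-e)$. For (3) take $e=\one_{[0,\lambda]}(a)$. For (4) pass from $e$ to $e+1-f$ in one direction and to $e\wedge f$ in the other.
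\end{proof}

Let $\zeta$ be a right-continuous $L^1(\N)$-valued process on a probability space $\Omega$. We define $\|\zeta\|_{\max}$ as the supremum of $\|(\zeta_t)_{t\in F}\|_{\max}$ over all finite sets $F$ of times, computed in $L^\infty(\Omega)\bar\otimes\N$. Since $L^\infty(\Omega)$ is central, the proof of (2) also applies to a random index. Therefore
\begin{equation}\label{eq:sup}
\E\sup_t\|\zeta_t\|_1\leq2\|\zeta\|_{\max}.
\end{equation}

\subsection{The logarithm of the determinant}
In this subsection $\tau(1)<\infty$. For positive invertible $A\in\N$ put $D(A)=\tau(\log A)$. The function $D$ is increasing and concave, and its derivative at $A$ is $h\mapsto\tau(A^{-1}h)$. Moreover, $D(cAc^*)=D(A)+D(cc^*)$ for invertible $c$ (see \cite{FuK}). For $y\in\N$, $A,B\geq1$ and $V\geq0$ define
\begin{gather*}
L(y)=D(1+yy^*)=D(1+y^*y),\qquad \ell_y(A,B)=L(A^{-1/2}yB^{-1/2}),\\
P_V(A)=D(A+V)-D(A).
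\end{gather*}
Since $t/(1+t)\leq\log(1+t)\leq t$, we have
\begin{equation}\label{eq:Lbounds}
\tau\big(y^*y(1+y^*y)^{-1}\big)\leq L(y)\leq\|y\|_2^2 .
\end{equation}
By the spectral theorem, for $0<p<2$ there is a constant $c_p\in(0,\infty)$ such that
\begin{equation}\label{eq:Lp}
\int_0^\infty L(y/\lambda)\lambda^{p-1}\ud\lambda=c_p\|y\|_p^p,
\qquad\text{and also}\qquad \sum_{j\in\Z}2^jL(2^{-j}y)\lesssim\|y\|_1 .
\end{equation}

\begin{lemma}\label{lem:det}
Let $y,z\in\N$, $A,B\geq1$ and $V\geq 0$.
\begin{enumerate}
\item $\ell_y(A,B)=D(A+yB^{-1}y^*)-D(A)=D(B+y^*A^{-1}y)-D(B)$.
\item $\ell_y(A,B)$ decreases in $A$ and in $B$, and $P_V(A)\geq0$ decreases in $A$.
\item $L(y)\leq\ell_y(A,B)+D(A)+D(B)$.
\item $\frac12L(y+z)+\frac12L(y-z)\leq L(y)+L(z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is the multiplicativity of the determinant. It implies (2), because $P_V(A)=\ell_{V^{1/2}}(A,1)$. For (3), apply (1) twice:
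\[
L(y)\leq D(A+yy^*)=D(A)+D(1+y^*A^{-1}y)\leq D(A)+D(B+y^*A^{-1}y).
\]
By concavity, the left-hand side of (4) is at most
$D(1+yy^*+zz^*)=L(y)+P_{zz^*}(1+yy^*)$. The last term is at most $P_{zz^*}(1)=L(z)$.
\end{proof}

\section{Adapted weights and decoupling}\label{sec:weights}

In this section we attach increasing weights to a sequence $(x_k)$, in such a way that the $k$-th weight depends only on $x_1,\dots,x_k$. We then compare their size with the Gaussian sum $\sum_k\gamma_kx_k$.

\subsection{The weights}
Assume $\tau(1)<\infty$ and let $x_1,\dots,x_n\in\N$. The \emph{weights of $(x_k)$} are given by $A_0=B_0=1$ and
\begin{equation}\label{eq:rec}
A_k=A_{k-1}+x_kB_{k-1}^{-1}x_k^*,\qquad B_k=B_{k-1}+x_k^*A_{k-1}^{-1}x_k .
\end{equation}
If all $x_k$ are self-adjoint, then $A_k=B_k$.

\begin{proposition}\label{prop:weights}
With $S=\sum_k\gamma_kx_k$ we have
\[
\sum_{k=1}^n\ell_{x_k}(A_{k-1},B_{k-1})=D(A_n)=D(B_n)\leq3\,\E L(S).
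\]
\end{proposition}

\begin{proof}
The equalities follow from Lemma \ref{lem:det}(1).

\emph{Step 1: Comparison with fixed weights.} Let $V,V'\geq0$. Fix $k$ and abbreviate $\ell=\ell_{x_k}$, $A=A_{k-1}$ and $B=B_{k-1}$. For every $C\geq B$, Lemma \ref{lem:det}(1) and (2) give
\[
\ell(A,C)-\ell(A+V,C)=P_V(A)-P_V(A+x_kC^{-1}x_k^*)\leq P_V(A_{k-1})-P_V(A_k).
\]
In the same way,
\[
\ell(A,B)-\ell(A,B+V')=P_{V'}(B_{k-1})-P_{V'}(B_k).
\]
We take $C=B+V'$, add these two relations, and use $\ell(A+V,B+V')\leq\ell(1+V,1+V')$. Summing over $k$ then yields
\begin{equation}\label{eq:compare}
D(A_n)\leq D(1+V)+D(1+V')+\sum_k\ell_{x_k}(1+V,1+V').
\end{equation}

\emph{Step 2: Choice of the fixed weights.} We apply \eqref{eq:compare} with $V=SS^*$ and $V'=S^*S$. By \eqref{eq:Lbounds},
\begin{equation}\label{eq:compare2}
D(A_n)\leq2L(S)+\sum_k\tau\big((1+S^*S)^{-1}x_k^*(1+SS^*)^{-1}x_k\big).
\end{equation}
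Since $\partial_{\bar\gamma_k}S=0$ and $\partial_{\bar\gamma_k}S^*=x_k^*$, we have
\begin{align*}
\partial_{\bar\gamma_k}\big[(1+S^*S)^{-1}S^*\big]
&=(1+S^*S)^{-1}x_k^*\big[1-S(1+S^*S)^{-1}S^*\big]\\
&=(1+S^*S)^{-1}x_k^*(1+SS^*)^{-1}.
\end{align*}
We now use the integration by parts formula $\E\,\partial_{\bar\gamma_k}F=\E\gamma_kF$. It shows that the sum in \eqref{eq:compare2} has expectation
\[
\sum_k\E\gamma_k\tau\big((1+S^*S)^{-1}S^*x_k\big)=\E\tau\big((1+S^*S)^{-1}S^*S\big)\leq\E L(S).\qedhere
\]
\end{proof}

\subsection{Decoupling}
Consider sequences adapted to a filtration $(\mathcal F_k)$ on a probability space. Two such sequences are \emph{tangent} if their $k$-th terms have the same conditional law given $\mathcal F_{k-1}$, for every $k$. A sequence $(d_k)$ is \emph{conditionally symmetric} if it is tangent to $(-d_k)$.

\begin{proposition}\label{prop:log}
Let $\tau(1)<\infty$. Assume one of the following.
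\begin{enumerate}
\item[(a)] $(d_k)$ and $(x_k)$ are tangent, conditionally symmetric sequences of simple $\N$-valued random variables.
\item[(b)] $x_k\in\N$ and $d_k=\xi_kx_k$, where the $\xi_k$ are independent symmetric scalar variables with $\E|\xi_k|^2\leq1$.
\end{enumerate}
Then $\E L(\sum_kd_k)\leq9\,\E L(\sum_k\gamma_kx_k)$. Consequently,
\[
\E\Big\|\sum_kd_k\Big\|_p^p\leq9\,\E\Big\|\sum_k\gamma_kx_k\Big\|_p^p,\qquad0<p<2 .
\]
\end{proposition}

\begin{proof}
Let $A_k,B_k$ be the weights of $(x_k)$. They are $\mathcal F_k$-measurable, and
\[
\E\ell_{d_k}(A_{k-1},B_{k-1})\leq\E\ell_{x_k}(A_{k-1},B_{k-1}).
\]
This follows from tangency in case (a) and from Jensen's inequality in case (b). Put $f_k=d_1+\dots+d_k$. By Lemma \ref{lem:det}(2), conditional symmetry and Lemma \ref{lem:det}(4),
\[
\E\ell_{f_k}(A_k,B_k)\leq\E\ell_{f_k}(A_{k-1},B_{k-1})
\leq\E\ell_{f_{k-1}}(A_{k-1},B_{k-1})+\E\ell_{d_k}(A_{k-1},B_{k-1}).
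\]
Hence $\E\ell_{f_n}(A_n,B_n)\leq\E D(A_n)$, and Lemma \ref{lem:det}(3) gives $\E L(f_n)\leq3\E D(A_n)$. Now apply Proposition \ref{prop:weights} pointwise. The last assertion follows by scaling and \eqref{eq:Lp}.
\end{proof}

The next corollary is known (see \cite{LPP,PR}), and we include its short proof.

\begin{corollary}\label{cor:GR}
For $0<p\leq1$ and $x_k\in L^p(\N)$,
\[
\E\Big\|\sum_k\gamma_kx_k\Big\|_p^p\eqsim_p\E\Big\|\sum_kr_kx_k\Big\|_p^p .
\]
The same holds for real Gaussian variables.
\end{corollary}

\begin{proof}
By approximation we may assume $\tau(1)<\infty$ and $x_k\in\N$. The estimate $\gtrsim$ is case (b) above. Choose $K$ with $9(\E|\gamma_1|^2\one_{|\gamma_1|>K})^{p/2}\leq\frac12$. By (b) and subadditivity,
\[
\tfrac12\,\E\Big\|\sum_k\gamma_kx_k\Big\|_p^p\leq\E\Big\|\sum_kr_k\gamma_k\one_{|\gamma_k|\leq K}x_k\Big\|_p^p
\leq\frac{2K^p}{2^p-1}\,\E\Big\|\sum_kr_kx_k\Big\|_p^p .
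\]
In the last step we split into real and imaginary parts, and wrote each number in $[-K,K]$ as $K\sum_{j\geq1}\pm2^{-j}$. Real and complex Gaussian sums are comparable by (b) and subadditivity.
\end{proof}

Let $(\xi_k)_{k=0}^n$ be independent random variables and let $(\xi_k')$ be an independent copy. For measurable functions $h_k$ with values in a separable subspace of a quasi-Banach space $X$, put
\begin{equation}\label{eq:decoupled}
d_k=h_k(\xi_0,\dots,\xi_{k-1},\xi_k),\qquad d_k'=h_k(\xi_0,\dots,\xi_{k-1},\xi_k').
\end{equation}
In distribution, every adapted sequence and its decoupled tangent sequence are of this form (see \cite{MS}). The space $X$ has the \emph{decoupling property} if $\E\|\sum_kd_k\|^s\leq C\,\E\|\sum_kd_k'\|^s$ for all such sequences of $s$-integrable variables. This property does not depend on $s\in(0,\infty)$ by \cite[Theorem 4.1]{CV}.

\begin{theorem}\label{thm:dec}
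Let $0<p\leq1$. Then $L^p(\N)$ has the decoupling property. More precisely, for $d_k,d_k'\in L^p(\Omega;L^p(\N))$ as in \eqref{eq:decoupled},
\[
\E\Big\|\sum_kd_k\Big\|_p^p\lesssim_p\E\Big\|\sum_kd_k'\Big\|_p^p .
\]
\end{theorem}

\begin{proof}
We may assume that $\tau(1)<\infty$ and that the $h_k$ are simple and $\N$-valued. Define $d_k''$ by means of a third copy $(\xi_k'')$. The sequences $(d_k-d_k')$ and $(d_k'-d_k'')$ are tangent and conditionally symmetric in the filtration generated by all three copies. Moreover, $(r_k(d_k'-d_k''))$ has the same law as $(d_k'-d_k'')$. By Proposition \ref{prop:log} and Corollary \ref{cor:GR},
\[
\E\Big\|\sum_k(d_k-d_k')\Big\|_p^p\lesssim_p\E\Big\|\sum_k(d_k'-d_k'')\Big\|_p^p\leq2\,\E\Big\|\sum_kd_k'\Big\|_p^p .
\]
The result follows by subadditivity.
\end{proof}

\begin{remark}
By \cite[Theorem 3.1]{HJX}, the Haagerup $L^p$-space of a $\sigma$-finite von Neumann algebra embeds isometrically into the closure of an increasing union of tracial $L^p$-spaces. Theorem \ref{thm:dec} therefore holds without a trace as well. In particular, the dual of every $C^*$-algebra has the decoupling property.
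\end{remark}

\section{The Davis theorem for noncommutative martingales}\label{sec:davis}

\subsection{Characterization of $H^1$}
We can now state the main result.

\begin{theorem}\label{thm:davis}
Every martingale $x=(x_k)_{k=0}^n$ in $L^1(\N)$ satisfies
\[
\|x\|_{H^1}\eqsim\|x\|_{\max}\eqsim\E\Big\|\sum_kr_kd_k\Big\|_1
\eqsim\max_{\eps_k=\pm1}\Big\|\sum_k\eps_kd_k\Big\|_1 .
\]
The constants do not depend on $n$, the algebra or the filtration.
\end{theorem}

The proof is given in Subsection \ref{subsec:proof}. In the next two subsections we assume $\tau(1)<\infty$, and all martingales are bounded and self-adjoint.

\subsection{Adapted truncations}
The following notion plays the role of a family of stopping times, one for each level $2^j$.

\begin{definition}
A \emph{truncation} is a family $q$ of projections $q_k^j\in\N_k$, where $0\leq k\leq n$ and $j\in\Z$, which decreases in $k$, increases in $j$, and satisfies $q_k^j=1$ for $k=0$ and for all large $j$. Its \emph{size} is
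\[
|q|=\sum_{j\in\Z}2^j\tau(1-q_n^j).
\]
\end{definition}

If $q$ and $\tilde q$ are truncations, then so is $q\wedge\tilde q$, and $|q\wedge\tilde q|\leq|q|+|\tilde q|$.

\begin{lemma}\label{lem:cuc}
For each $j\in\Z$ let $1=A_0^j\leq\dots\leq A_n^j$ with $A_k^j\in\N_k$, and assume $A_n^j\leq2$ for all large $j$. Then there is a truncation $q$ such that
\[
\|(A_k^j)^{1/2}q_k^j\|_\infty^2\leq2,\qquad|q|\leq3\sum_j2^jD(A_n^j).
\]
\end{lemma}

\begin{proof}
Fix $j$ and omit it from the notation. Put $e_0=1$ and
\[
e_k=e_{k-1}\one_{[0,2]}(e_{k-1}A_ke_{k-1}).
\]
Then $(e_k)$ is a decreasing adapted sequence of projections and $e_kA_ke_k\leq2$.

For a projection $e$ and $A\geq1$ let $D_e(A)=D(eAe+1-e)\geq0$. The derivative of $D_e$ at $A$ is $h\mapsto\tau((eAe)^{-1}h)$, with the inverse taken in $e\N e$. Now $A^{1/2}(eAe)^{-1}A^{1/2}$ is the projection onto the range of $A^{1/2}e$. Therefore $(eAe)^{-1}$ increases with $e$, and $D_e(A)-D_f(A)$ increases with $A$ whenever $f\leq e$. It follows that
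\[
D_{e_{k-1}}(A_n)-D_{e_k}(A_n)\geq D_{e_{k-1}}(A_k)-D_{e_k}(A_k)\geq\tau(e_{k-1}-e_k)\log2 .
\]
Summing over $k$ gives $\tau(1-e_n)\log2\leq D(A_n)$.

Finally, put $q_k^j=\bigwedge_{i\geq j}e_k^i$. Then $|q|\leq2\sum_i2^i\tau(1-e_n^i)$.
\end{proof}

We first construct a truncation from the Gaussian norm.

\begin{proposition}\label{prop:sq}
For every martingale $x$ there is a truncation $q$ such that $\|q_k^jd_kq_k^j\|_\infty\leq2^{j+1}$ and
\[
|q|+\sum_{j,k}2^{-j}\|q_k^jd_kq_k^j\|_2^2\lesssim\E\Big\|\sum_k\gamma_kd_k\Big\|_1 .
\]
\end{proposition}

\begin{proof}
Let $A_k^j$ be the weights of $(2^{-j}d_k)_k$. Since $A_n^j\leq1+4^{-j}\sum_kd_k^2$, Lemma \ref{lem:cuc} provides a truncation $q$. By Proposition \ref{prop:weights} and \eqref{eq:Lp},
\[
|q|\lesssim\sum_j2^jD(A_n^j)\lesssim\E\Big\|\sum_k\gamma_kd_k\Big\|_1 .
\]
Fix $j$ and omit it from the notation. Put
\[
u_k=2^{-j}A_{k-1}^{-1/2}d_kA_{k-1}^{-1/2},\qquad w_k=2^{-j}A_k^{-1/2}d_kA_{k-1}^{-1/2}.
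\]
Since $A_k=A_{k-1}^{1/2}(1+u_k^2)A_{k-1}^{1/2}$, we have $w_k^*w_k=u_k^2(1+u_k^2)^{-1}$. Thus $\|w_k\|_\infty\leq1$ and $\sum_k\|w_k\|_2^2\leq\sum_kL(u_k)=D(A_n)$. It remains to observe that
\[
q_kd_kq_k=2^j(q_kA_k^{1/2})\,w_k\,(A_{k-1}^{1/2}q_k),
\]
and that both outer factors have norm at most $\sqrt2$.
\end{proof}

The projections in \eqref{eq:max} may depend on the whole sequence. We show next that they can be chosen to be adapted.

\begin{proposition}\label{prop:max}
For every martingale $x$ there is a truncation $q$ such that $\|q_k^jx_kq_k^j\|_\infty\leq2^{j+5}$ and $|q|\lesssim\|x\|_{\max}$.
\end{proposition}

\begin{proof}
We may assume $x\neq0$.

\emph{Step 1: A fixed weight.} Choose almost optimal projections for each $m_x(2^i)$ and take infima as in Lemma \ref{lem:cuc}. By \eqref{eq:dyadic} this gives increasing projections $f^i\in\N$, equal to $1$ for large $i$, such that
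\[
\max_k\|f^ix_kf^i\|_\infty\leq2^i,\qquad\sum_i2^i\tau(1-f^i)\leq5\|x\|_{\max}.
\]
Fix $j$. Put $\pi_0=f^j$ and $\pi_a=f^{j+a}-f^{j+a-1}$ for $a\geq1$, and define $V\geq0$ by $1+V=\sum_{a\geq0}16^a\pi_a$. Let $y_k=2^{-j-2}x_k$. Since $\|\pi_ax_k\pi_b\|_\infty\leq2^{j+a+b}$, we obtain
\begin{equation}\label{eq:V}
\|(1+V)^{-1/2}y_k(1+V)^{-1/2}\|_\infty\leq1,\qquad
D(1+V)=\log16\sum_{i\geq j}\tau(1-f^i).
\end{equation}

\emph{Step 2: Adapted weights.} Put $A_0=1$. To define $A_k$, start with $A=A_{k-1}$ and let
\[
u=A^{-1/2}y_kA^{-1/2},\qquad\mu=\|u\|_\infty,\qquad e=\one_{(\mu/2,\mu]}(|u|).
\]
If $\mu\leq4$, put $A_k=A$. Otherwise replace $A$ by $A_+=A^{1/2}(1+e)A^{1/2}$ and repeat. The new $u$ is unitarily equivalent to $(1+e)^{-1/2}u(1+e)^{-1/2}$, so its norm is at most $\mu/2$. Hence the procedure terminates. It produces increasing weights $A_k\in\N_k$ with
\begin{equation}\label{eq:feasible}
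\|A_k^{-1/2}y_kA_k^{-1/2}\|_\infty\leq4 .
\end{equation}

\emph{Step 3: The cost of one replacement.} Put $T=A^{1/2}(A+V)^{-1}A^{1/2}$. Then $0\leq T\leq1$, and $\|TuT\|_\infty\leq1$ by \eqref{eq:V} and $A\geq1$. Let $v=e\operatorname{sgn}(u)$. We write $u=TuT+(1-T)u+Tu(1-T)$ and apply the Cauchy--Schwarz inequality to the last two terms. This gives
\[
\frac\mu2\tau(e)\leq\tau(vu)\leq\tau(e)+2\mu\,\tau(e)^{1/2}\|(1-T)e\|_2 .
\]
Since $\mu>4$, it follows that
\[
\tau(e)\leq64\|(1-T)e\|_2^2\leq64\,\tau(e(1-T)e).
\]
Next, $D(A_+)-D(A)=\tau(e)\log2$ and $D(A_++V)-D(A+V)=D(1+eTe)$. Since $\log2-\log(1+t)\geq(1-t)/2$ on $[0,1]$, we find
\[
P_V(A)-P_V(A_+)\geq\tfrac12\tau(e(1-T)e)\geq\tfrac1{128}\big(D(A_+)-D(A)\big).
\]
Summing over all replacements yields $D(A_n)\leq128P_V(1)=128D(1+V)$.

\emph{Step 4: Conclusion.} Denote the weights of level $j$ by $A_k^j$. For large $j$ no replacement is made. By Step 3 and \eqref{eq:V}, we have $\sum_j2^jD(A_n^j)\lesssim\|x\|_{\max}$. Now apply Lemma \ref{lem:cuc} and \eqref{eq:feasible}.
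\end{proof}

\subsection{Predictable control}
To preserve the martingale property, $d_k$ has to be cut by $q_{k-1}^j$ rather than by $q_k^j$. We therefore put
\[
W(d,q)=\sum_{j,k}2^{-j}\|q_{k-1}^jd_kq_{k-1}^j\|_2^2 .
\]

\begin{lemma}\label{lem:pred}
Let $x$ be a martingale and let $q$ be a truncation.
\begin{enumerate}
\item $\|x\|_{H^1}+\|x\|_{\max}\lesssim|q|+W(d,q)$.
\item If $\|q_{k-1}^jx_kq_{k-1}^j\|_\infty\leq K2^j$ for all $j,k$, then $W(d,q)\lesssim_K|q|+\|x_n\|_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $W_j=\sum_k\|q_{k-1}^jd_kq_{k-1}^j\|_2^2$.

(1): We may assume $W(d,q)<\infty$, so that $W_j\to0$ as $j\to-\infty$. Then $d_k=\sum_j(y_k^j+z_k^j)$ in $L^2$, where
\[
y_k^j=(q_{k-1}^j-q_{k-1}^{j-1})d_kq_{k-1}^j,\qquad z_k^j=q_{k-1}^{j-1}d_k(q_{k-1}^j-q_{k-1}^{j-1}).
\]
These are martingale differences. Since $y_k^j=(1-q_n^{j-1})y_k^j$, the Cauchy--Schwarz inequality gives
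\[
\Big\|\Big(\sum_ky_k^j(y_k^j)^*\Big)^{1/2}\Big\|_1\leq\tau(1-q_n^{j-1})^{1/2}W_j^{1/2}
\leq2^j\tau(1-q_n^{j-1})+2^{-j}W_j .
\]
The column norm of $(z_k^j)_k$ is estimated in the same way. Summing over $j$ bounds $\|x\|_{H^1}$.

For the maximal function fix $j$, and consider the martingale $w_k=\sum_{i\leq k}q_{i-1}^jd_iq_{i-1}^j$. It satisfies $w_k^2\leq\cE_k(w_n^2)$ and $\|w_n\|_2^2=W_j$. Cuculescu's inequality provides a projection $f$ with $\|w_kf\|_\infty\leq2^j$ for all $k$ and $\tau(1-f)\leq4^{-j}W_j$. For $e=f\wedge q_n^j$ we have $ex_ke=ew_ke$. Hence $m_x(2^j)\leq\tau(1-q_n^j)+4^{-j}W_j$, and \eqref{eq:dyadic} applies.

(2): Fix $j$, omit it from the notation, and put $\lambda=K2^j$. By orthogonality and by the hypothesis, respectively,
\begin{align*}
\|q_{k-1}d_kq_{k-1}\|_2^2&=\|q_{k-1}x_kq_{k-1}\|_2^2-\|q_{k-1}x_{k-1}q_{k-1}\|_2^2,\\
\|q_{k-1}x_kq_{k-1}\|_2^2&\leq\|q_kx_kq_k\|_2^2+2\lambda^2\tau(q_{k-1}-q_k).
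\end{align*}
The singular values of $q_nx_nq_n$ are bounded by $\lambda$ and by those of $x_n$. Summing over $k$, we therefore obtain
\[
W_j\leq\tau\big(\min\{|x_n|,\lambda\}^2\big)+2\lambda^2\tau(1-q_n).
\]
Multiply by $2^{-j}$ and sum over $j$.
\end{proof}

The passage from adapted to predictable control is made by a Davis decomposition.

\begin{lemma}\label{lem:davis}
Let $x$ be a martingale and let $q$ be a truncation with $\|q_k^jd_kq_k^j\|_\infty\leq K2^j$. Then $d_k=g_k+h_k$, where $g$ and $h$ are bounded self-adjoint martingale differences such that $\sum_k\|h_k\|_1\leq8K|q|$ and
\begin{equation}\label{eq:g}
\|q_{k-1}^lg_kq_{k-1}^l\|_s\leq4\sum_{j\leq l}\|q_k^jd_kq_k^j\|_s,\qquad l\in\Z,\ s\in\{2,\infty\}.
\end{equation}
\end{lemma}

\begin{proof}
Put $a_k^j=\frac12(q_k^j-q_k^{j-1})d_k(q_k^j+q_k^{j-1})$. Then $\|a_k^j\|_s\leq\|q_k^jd_kq_k^j\|_s$, and
\[
a_k^j+(a_k^j)^*=q_k^jd_kq_k^j-q_k^{j-1}d_kq_k^{j-1}.
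\]
Moreover, $a_k^j=(1-q_k^{j-1})a_k^j$. Hence $d_k=b_k+b_k^*+c_k+c_k^*$ with the norm convergent series
\[
b_k=\sum_j(1-q_{k-1}^{j-1})a_k^j,\qquad c_k=\sum_j(q_{k-1}^{j-1}-q_k^{j-1})a_k^j .
\]
Let $g_k=(I-\cE_{k-1})(b_k+b_k^*)$ and $h_k=(I-\cE_{k-1})(c_k+c_k^*)$. The estimate for $h$ follows from
\[
\sum_k\|c_k\|_1\leq\sum_jK2^j\tau(1-q_n^{j-1})=2K|q| .
\]
For $j>l$ we have $q_{k-1}^l(1-q_{k-1}^{j-1})=0$, so $\|q_{k-1}^lb_k\|_s\leq\sum_{j\leq l}\|a_k^j\|_s$. Since $q_{k-1}^l\in\N_{k-1}$, this gives \eqref{eq:g}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:davis}}\label{subsec:proof}

\begin{proof}
\emph{Step 1: Reductions.} Each of the four quantities is invariant under adjoints, satisfies the triangle inequality up to a factor $2$, and is at most $C_n\|x_n\|_1$. Let $e_\alpha\uparrow1$ be projections in $\N_0$ of finite trace. The martingales $e_\alpha xe_\alpha$ converge to $x$ in $L^1$. For these martingales the four quantities are the same in $\N$ and in $e_\alpha\N e_\alpha$ (see Lemma \ref{lem:max}(4)). Thus we may assume $\tau(1)<\infty$. By a second approximation we may take $x$ bounded, and by passing to real and imaginary parts we may take it self-adjoint.

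Define
\[
\rho(x)=\inf\Big\{|q|+W(g,q)+\sum_k\|h_k\|_1\Big\},
\]
where $q$ runs over all truncations and $d=g+h$ over all decompositions into bounded self-adjoint martingale differences.

\emph{Step 2: All four quantities are $\lesssim\rho(x)$.} The martingale with differences $h$ has $H^1$-norm at most $\sum_k\|h_k\|_1$. The same bound holds for its maximal norm, by Lemma \ref{lem:max}(3) with $a=\sum_k|h_k|$. Together with Lemma \ref{lem:pred}(1) this gives
\[
\|x\|_{H^1}+\|x\|_{\max}\lesssim\rho(x).
\]
The quantity $\rho$ is invariant under changes of the signs of the $d_k$. By Lemma \ref{lem:max}(2) it follows that $\|\sum_k\eps_kd_k\|_1\lesssim\rho(x)$ for all signs.

\emph{Step 3: The lower bound by signs.} Take $q$ from Proposition \ref{prop:sq} and $g,h$ from Lemma \ref{lem:davis}. By Young's convolution inequality,
\[
\sum_l2^{-l}\Big(\sum_{j\leq l}\alpha_j\Big)^2\lesssim\sum_j2^{-j}\alpha_j^2,\qquad\alpha_j\geq0 .
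\]
Thus \eqref{eq:g} implies $W(g,q)\lesssim\sum_{j,k}2^{-j}\|q_k^jd_kq_k^j\|_2^2$. By Corollary \ref{cor:GR},
\[
\rho(x)\lesssim\E\Big\|\sum_k\gamma_kd_k\Big\|_1\lesssim\E\Big\|\sum_kr_kd_k\Big\|_1 .
\]
The right-hand side is at most $\max_\eps\|\sum_k\eps_kd_k\|_1$. It is also at most $\|x\|_{H^1}$, by the concavity of $a\mapsto\tau(a^{1/2})$.

\emph{Step 4: The lower bound by the maximal function.} Take $q$ from Proposition \ref{prop:max}. Since $q_k^j\leq q_{k-1}^j$, we have $\|q_k^jd_kq_k^j\|_\infty\leq2^{j+6}$. Lemma \ref{lem:davis} gives $d=g+h$ with
\[
\sum_k\|h_k\|_1\lesssim\|x\|_{\max},\qquad\|q_{k-1}^jg_kq_{k-1}^j\|_\infty\lesssim2^j .
\]
Let $y$ be the martingale with differences $g$. By Lemma \ref{lem:max} we have $\|y\|_{\max}\lesssim\|x\|_{\max}$.

We apply Proposition \ref{prop:max} a second time, now to $y$. Call the resulting truncation $\tilde q$ and put $\hat q=q\wedge\tilde q$. Then $|\hat q|\lesssim\|x\|_{\max}$ and
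\[
\|\hat q_{k-1}^jy_k\hat q_{k-1}^j\|_\infty\leq\|\tilde q_{k-1}^jy_{k-1}\tilde q_{k-1}^j\|_\infty+\|q_{k-1}^jg_kq_{k-1}^j\|_\infty\lesssim2^j .
\]
By Lemma \ref{lem:pred}(2) and Lemma \ref{lem:max}(2),
\[
W(g,\hat q)\lesssim|\hat q|+\|y_n\|_1\lesssim\|x\|_{\max}.
\]
Hence $\rho(x)\lesssim\|x\|_{\max}$, and the proof is complete.
\end{proof}

\subsection{Further consequences}
For an infinite filtration, $H^1$ is the completion of the finite martingales. Applying Theorem \ref{thm:davis} to blocks of differences gives the following.

\begin{corollary}
A martingale belongs to $H^1$ if and only if $\sum_kd_k$ converges unconditionally in $L^1(\N)$.
\end{corollary}

Recall that $\|x\|_{L^1(\ell^\infty)}$ is the infimum of $\|a\|_2\|b\|_2$ over all factorizations $x_k=ay_kb$ with $\|y_k\|_\infty\leq1$.

\begin{corollary}
Every martingale satisfies $\|x\|_{H^1}\lesssim\|x\|_{L^1(\ell^\infty)}$.
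\end{corollary}

\begin{proof}
Normalize so that $\|a\|_2=\|b\|_2$. The projections $\one_{[0,\lambda]}(aa^*+b^*b)$ show that $\|x\|_{\max}\leq2\|a\|_2\|b\|_2$.
\end{proof}

\begin{corollary}
The space $L^1(\N)$ is {\rm UMD}$^-$. More precisely, for $1\leq s<\infty$ and every $L^1(\N)$-valued martingale $(f_k)_{k=0}^n$ on a probability space, with $f_0=0$ and differences $d_k$,
\[
\E\max_k\|f_k\|_1^s\lesssim_s\E\Big\|\sum_kr_kd_k\Big\|_1^s .
\]
\end{corollary}

\begin{proof}
For $s=1$ apply Theorem \ref{thm:davis} in $L^\infty(\Omega)\bar\otimes\N$ and use \eqref{eq:sup}. For $s>1$ put $f^\star=\max_k\|f_k\|_1$ and $\Gamma=\E_r\|\sum_kr_kd_k\|_1$, where only the signs are averaged. For $A\in\mathcal F_m$, the case $s=1$ and the bound $\|d_m\|_1\leq\Gamma$ give
\[
\E\one_A\max_{k\geq m}\|f_k-f_{m-1}\|_1\lesssim\E\one_A\Gamma .
\]
Let $A$ be the event that $m$ is the first time at which $\|f_m\|_1>\lambda$, and sum over $m$. This gives $\lambda\P(f^\star>2\lambda)\lesssim\E\,\Gamma\one_{f^\star>\lambda}$. Now integrate against $\lambda^{s-2}\ud\lambda$ and apply H\"older's inequality.
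\end{proof}

\section{Stochastic integration in noncommutative $L^1$-spaces}\label{sec:int}

In this section $X=L^1(\N)$ is regarded as a real Banach space. Let $H$ be a separable real Hilbert space, let the filtration satisfy the usual conditions, and let $M\in\Mvar(H)$. Recall from \cite{VY} that if $\phi$ is progressive and $Q_M^{1/2}\phi\in L^2(\R_+,[[M]];H)$ a.s., then $\int_0^\cdot\phi\ud M$ is a continuous local martingale. Its quadratic variation is $\int_0^\cdot\|Q_M^{1/2}\phi\|^2\ud[[M]]$. We abbreviate
\[
\gamma_M=\gamma(L^2(\R_+,[[M]];H),X),
\]
and refer to \cite{HNVW} for $\gamma$-radonifying operators.

\subsection{Characterization of stochastic integrability}
Let $\Phi:\R_+\times\Omega\to\mathcal L(H,X)$ be $H$-strongly progressively measurable, and assume that $\Phi Q_M^{1/2}$ is scalarly in $L^2(\R_+,[[M]];H)$ a.s. We call $\Phi$ \emph{stochastically integrable} if there is an $X$-valued process $\Phi\cdot M$ with bounded continuous paths such that
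\[
\lb\Phi\cdot M,x^*\rb=\int_0^\cdot\Phi^*x^*\ud M,\qquad x^*\in X^*.
\]
Let $\mathcal V$ be the set of Borel functions $v:\R_+\to[-1,1]$.

\begin{theorem}\label{thm:int}
For $\Phi$ as above the following assertions are equivalent:
\begin{enumerate}
\item $v\Phi$ is stochastically integrable for every $v\in\mathcal V$;
\item $\Phi Q_M^{1/2}\in\gamma_M$ almost surely.
\end{enumerate}
In this case, for all $0<s<\infty$,
\begin{equation}\label{eq:twosided}
\sup_{v\in\mathcal V}\E\sup_{t\geq0}\|((v\Phi)\cdot M)_t\|_1^s\eqsim_s\E\|\Phi Q_M^{1/2}\|_{\gamma_M}^s .
\end{equation}
Moreover, $\Phi$ is stochastically integrable with $\|\Phi\cdot M\|_{\max}<\infty$ if and only if {\rm(2)} holds with $\E\|\Phi Q_M^{1/2}\|_{\gamma_M}<\infty$, and then
\begin{equation}\label{eq:BDG}
\|\Phi\cdot M\|_{\max}\eqsim\E\|\Phi Q_M^{1/2}\|_{\gamma_M}.
\end{equation}
\end{theorem}

If $X$ is infinite dimensional, then it is not a UMD space. By \cite{Ga86}, the supremum over $v$ in \eqref{eq:twosided} therefore cannot be omitted.

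\subsection{Proof of Theorem \ref{thm:int}}
We use two known results, neither of which requires the UMD property.

\begin{enumerate}
\item[(A)] Let $\sigma_u=\inf\{t:[[M]]_t>u\}$. On an enlarged probability space there is an $H$-cylindrical Brownian motion $W_H$ such that
\[
\int_0^t\phi\ud M=\int_0^{[[M]]_t}(Q_M^{1/2}\phi)\circ\sigma\ud W_H
\]
for all $\phi$ as above. Here compositions are set equal to zero where $\sigma=\infty$. Composition with $\sigma$ preserves $\gamma$-norms. See \cite[Lemma 4.5, Proposition 4.7 and the scalar case of Theorem 4.9]{VY}.
\item[(B)] Let $Y$ be a Banach space with the decoupling property. Every $H$-strongly progressive process $\Psi$ which is a.s.\ in $\gamma(L^2(\R_+;H),Y)$ is stochastically integrable with respect to $W_H$, and
\[
\E\sup_t\|(\Psi\cdot W_H)_t\|^s\leq C\,\E\|\Psi\|_\gamma^s,\qquad0<s<\infty,
\]
where $C$ depends only on $s$ and the decoupling constant of $Y$. This is \cite[Theorem 5.4]{CV} on bounded intervals. It extends to $\R_+$ by localization, since $\|\one_{[T,\infty)}\Psi\|_\gamma\to0$ a.s.\ as $T\to\infty$.
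\end{enumerate}

The lower estimates come from the following lemma. For a partition $\pi=\{0=t_0<\dots<t_n\}$ and a process $\zeta$, write $\Delta_k\zeta=\zeta_{t_k}-\zeta_{t_{k-1}}$ and $Z_\pi=\sum_kr_k\Delta_k\zeta$.

\begin{lemma}\label{lem:clt}
Let $\Phi$ be stochastically integrable and let $\zeta=\Phi\cdot M$. If the family $(Z_\pi)_\pi$ is bounded in probability, then $\Phi Q_M^{1/2}\in\gamma_M$ a.s., and
\[
\E\|\Phi Q_M^{1/2}\|_{\gamma_M}^s\lesssim_s\sup_\pi\E\|Z_\pi\|_1^s,\qquad0<s<\infty .
\]
\end{lemma}

\begin{proof}
Put $\Psi=\Phi Q_M^{1/2}$ and $\mathcal H=L^2(\R_+,[[M]];H)$. Let $(x_i^*)$ be unit vectors which are norming for a closed separable subspace containing the ranges of $\Phi$ and $\zeta$. Choose partitions $\pi_n$ of $[0,n]$ so fine that, almost surely, $\max_k\|\Delta_k\zeta\|_1\to0$ and
\[
\sum_k\lb\Delta_k\zeta,x_i^*\rb\lb\Delta_k\zeta,x_l^*\rb\to\lb\Psi^*x_i^*,\Psi^*x_l^*\rb_{\mathcal H}\qquad\text{for all }i,l .
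\]
Fix such an $\omega$. By Lindeberg's theorem, the finite dimensional distributions of $(\lb Z_{\pi_n},x_i^*\rb)_i$ converge to those of a Gaussian sequence $(G_i)$ with this covariance. We denote expectation for fixed $\omega$ by $\E'$. By Fatou's lemma, $G=\sup_i|G_i|$ is a.s.\ finite and $\E\E'G^s\leq\sup_\pi\E\|Z_\pi\|_1^s$. For a.e.\ $\omega$ all moments of $G$ are then finite and equivalent.

For $f\in\mathcal H$ supported in a bounded set on which $\|\Psi\|$ is bounded, define $Rf=\int\Psi f\ud[[M]]$. Then
\[
\|Rf\|_1=\sup_i|\lb f,\Psi^*x_i^*\rb_{\mathcal H}|\leq\|f\|_{\mathcal H}(\E'G^2)^{1/2}.
\]
Thus $R$ extends to a bounded operator, which is represented by $\Psi$. For every finite orthonormal system $(f_m)$ and independent standard real Gaussian variables $(g_m)$, Jensen's inequality gives $\E'\|\sum_mg_mRf_m\|_1^2\leq\E'G^2$. The space $X$ does not contain $c_0$. By the theorem of Hoffmann-J{\o}rgensen and Kwapie\'n \cite{HNVW}, it follows that $R\in\gamma_M$ and $\|R\|_{\gamma_M}^2\leq\E'G^2$.
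\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:int}]
(2) $\Rightarrow$ (1): Let $v\in\mathcal V$ and $\Psi=(v\Phi Q_M^{1/2})\circ\sigma$. By (A) and the ideal property, $\|\Psi\|_\gamma\leq\|\Phi Q_M^{1/2}\|_{\gamma_M}$ a.s. By Theorem \ref{thm:dec} and (B), the integral $\Psi\cdot W_H$ exists. Put $\zeta_t=(\Psi\cdot W_H)_{[[M]]_t}$. By (A),
\[
\lb\zeta,x^*\rb=\int_0^\cdot v\Phi^*x^*\ud M,\qquad x^*\in X^*.
\]
Since $\zeta$ is separably valued, this identity also shows that $\zeta$ is defined on the original probability space. This proves (1) and the upper estimate in \eqref{eq:twosided}.

(1) $\Rightarrow$ (2): Consider the linear map $v\mapsto(v\Phi)\cdot M$. Its domain is the Banach space of bounded Borel functions, and its target carries the complete metric of uniform convergence in probability. Testing against each $x^*$ shows that its graph is closed. Hence the image of $\mathcal V$ is bounded in probability. For fixed signs,
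\[
Z_\pi=((v\Phi)\cdot M)_{t_n}\qquad\text{with}\qquad v=\sum_kr_k\one_{(t_{k-1},t_k]}.
\]
Lemma \ref{lem:clt} now gives (2) and the lower estimate in \eqref{eq:twosided}.

It remains to prove the last assertion. If either of the two conditions holds, then $\zeta=\Phi\cdot M$ exists and $\E\sup_t\|\zeta_t\|_1<\infty$, by \eqref{eq:sup} or \eqref{eq:twosided}. So $\zeta$ is a martingale. Theorem \ref{thm:davis}, applied in $L^\infty(\Omega)\bar\otimes\N$, shows that
\[
\|\zeta\|_{\max}\eqsim\sup_\pi\E\|Z_\pi\|_1 .
\]
The equivalence and \eqref{eq:BDG} now follow from Lemma \ref{lem:clt} and \eqref{eq:twosided}.
\end{proof}

\subsection{Integrators with jumps}
For elementary $\Phi$ and any cylindrical local martingale $M$, the integral $\Phi\cdot M$ is a local martingale in a finite dimensional subspace of $X$. The next result therefore gives two-sided estimates without any assumption on the structure of $M$. For UMD spaces the corresponding statement is in \cite{Y}.

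\begin{corollary}\label{cor:jumps}
Let $N$ be a c\`adl\`ag local martingale with $N_0=0$ and values in a finite dimensional real subspace $F$ of $X$. For a covariance $Q$ on $F$, let $\Gamma(Q)$ be the expected norm of a centered Gaussian vector with covariance $Q$. Then
\[
\|N\|_{\max}\eqsim\E\,\Gamma([N]_\infty),
\]
with constants independent of $F$. Here $[N]$ is the matrix of covariations, and the right-hand side is infinite unless $[N]_\infty$ is finite a.s.
\end{corollary}

\begin{proof}
The function $\Gamma$ is continuous, and $\Gamma(Q)\eqsim_F(\operatorname{tr}Q)^{1/2}$. If $\E\sup_t\|N_t\|_1=\infty$, then both sides are infinite, by \eqref{eq:sup} and the scalar Davis inequality. Otherwise $N$ is a martingale. Given a finite set of times, choose partitions $\pi_n$ containing it such that
\[
Q_n=\sum_k\Delta_kN\otimes\Delta_kN\to[N]_\infty\qquad\text{in probability}.
\]
The variables $\Gamma(Q_n)$ are uniformly integrable. This follows from the theorem of de la Vall\'ee Poussin and the Burkholder--Davis--Gundy inequality for moderate convex functions. By Theorem \ref{thm:davis} and Corollary \ref{cor:GR},
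\[
\|(N_t)_{t\in\pi_n}\|_{\max}\eqsim\E\,\Gamma(Q_n)\to\E\,\Gamma([N]_\infty).
\]
Since the finite set was arbitrary, the result follows.
\end{proof}

\end{document}
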